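\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\dist}{dist}

\title{On the solvability of the boundary distance and\\ marked length spectrum inverse problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two inverse problems ask for a Riemannian metric given lengths of its
geodesics. In the first the metric is simple and the data are the distances
between boundary points. In the second the manifold is closed and negatively
curved, and the data are the marked length spectrum. We prove the generic form
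of the corresponding uniqueness conjectures, due to Michel and to Burns and
Katok, in every dimension $n\geq3$. In each conformal class, every smooth metric
outside a meagre set of measure zero is determined by its data, up to isometry,
among all simple (respectively, negatively curved) metrics. The competing metric
need not be close to the given one, conformal to it, or generic. The proof
compares the linearized problems at two metrics with the same data. We also show
that a conjugacy between geodesic flows in negative curvature is smooth as soon
as one closed geodesic is non-resonant.
\end{abstract}

\section{Introduction}

Can a metric be found from the lengths of some of its geodesics? Think of a body
in which the speed of waves depends on position and direction. Signals follow
the geodesics of a metric $g$, and an observer confined to the surface can time
them between any two surface points. On a closed manifold, lengths of closed
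geodesics replace these travel times. This gives two inverse problems.
\begin{itemize}
\item[] {\bf Boundary distance problem}: Find a simple metric on a compact
manifold from the distances between boundary points.
\item[] {\bf Marked length spectrum problem}: Find a negatively curved metric on
a closed manifold from the length of the closed geodesic in each free homotopy
class.
\end{itemize}
The metric can only be found up to a change of coordinates. We call it {\em
rigid} when there is no other ambiguity. Michel \cite{Mi} conjectured that all
simple metrics are rigid, and Burns and Katok \cite{BK} that all negatively
curved metrics are. Both conjectures are theorems in dimension two.

We prove that in every dimension $n\geq3$, almost every simple metric is rigid
(theorem~\ref{thm:bd}) and almost every negatively curved metric is rigid
(theorem~\ref{thm:mls}). The exceptions are negligible in measure and in
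category, even inside each conformal class. In particular the rigid metrics are
residual and dense in the $C^\infty$ topology. Only the metric that produces the
data is assumed generic, and the competing metric is arbitrary in its class. We
do not show that the exceptional set is empty, so the two conjectures are not
proved here in full.

\subsection{Applications}
The boundary distance problem models travel time tomography in anisotropic
media, as in seismology and ultrasound imaging. Local uniqueness leaves open the
possibility that a medium far from the true one fits the data exactly.
Theorem~\ref{thm:bd} excludes this for almost every simple medium. In dynamics,
theorem~\ref{thm:mls} says that the marked periods of a typical geodesic flow in
negative curvature determine the geometry beneath it.

\subsection{Contents}
Earlier results are reviewed in \S\ref{sec:related}, and \S\ref{sec:discrete}
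describes a related discrete method. The two problems and their
common tools are set up in \S\ref{sec:setup}. Boundary distances are treated in
\S\ref{sec:bd} and the marked length spectrum in \S\ref{sec:mls}. Open questions
are collected in \S\ref{sec:discussion}. The proof that conjugacies are smooth
is independent of the rest and is deferred to Appendix~\ref{sec:smooth}.

\section{Related work}\label{sec:related}
This review covers the results known to us, and may miss very recent preprints.

\subsection{Boundary distance problem}
Mukhometov \cite{Mu} proved uniqueness for two conformal simple metrics, and
Pestov and Uhlmann \cite{PU} proved Michel's conjecture for surfaces. In higher
dimensions, Burago and Ivanov \cite{BI} proved rigidity of metrics close to a
flat or hyperbolic one. Stefanov, Uhlmann and Vasy \cite{SUV} proved it under a
convex foliation condition, which covers simple metrics without focal points and
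those of non-negative curvature.

The closest result is by Stefanov and Uhlmann \cite{SU05}. They show that a
generic simple metric has a neighborhood within which uniqueness holds, and that
uniqueness holds for a generic set of {\em pairs} of metrics. Neither statement
excludes that every metric in some open set has a distant twin with the same
data. Theorem~\ref{thm:bd} excludes this with no curvature or foliation
hypothesis. Unlike \cite{SU05}, it gives no stability estimate.

\subsection{Marked length spectrum problem}
The conformal case goes back to Katok \cite{Ka}, and the case of surfaces is due
to Otal \cite{Ot} and Croke \cite{Cr}. Hamenst\"adt \cite{Ha99}, using
\cite{BCG}, proved that locally symmetric metrics are rigid. Guillarmou and
Lefeuvre \cite{GL} proved local uniqueness near every negatively curved metric;
see also \cite{GKL}. To our knowledge, no smooth metric of dimension $n\geq3$
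other than the locally symmetric ones was known to be rigid.

\subsection{Regularity of conjugacies}
Conjugacies between contact Anosov flows are differentiable in dimension three
\cite{FO}, and in higher dimensions under a bunching condition \cite{GRH}.
Theorem~\ref{thm:smooth} replaces bunching by a generic condition on one orbit
of one of the two flows.

\section{Relation with the discrete approach}\label{sec:discrete}
This section is for comparison only.

\subsection{The discrete inverse conductivity problem}
Boyer, Garzella and Guevara Vasquez \cite{BGG} study the recovery of edge
weights $\sigma$ on a graph from the Dirichlet to Neumann map $\Lambda_\sigma$.
They begin with the interior identity
\[
u_B^T(\Lambda_{\sigma_1}-\Lambda_{\sigma_2})v_B
=(\sigma_1-\sigma_2)^T[(\nabla u)\odot(\nabla v)],
\]
in which $u,v$ are solutions for $\sigma_1,\sigma_2$. It turns uniqueness into a
linear question about the span of products of gradients of solutions. One
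example where these products span the whole space then gives, by analyticity,
uniqueness for almost all pairs $(\sigma_1,\sigma_2)$.

\subsection{Parallels with the geometric setting}
We also derive uniqueness almost everywhere from products of
solutions. The velocity $\dot\gamma$ of a geodesic is the gradient of a solution
to the eikonal equation, and our interior identity pairs a change of metric with
$\dot\gamma\otimes\dot\gamma$. Their passage from one example to almost all
parameters gives lemma~\ref{lem:nonres}.

A further step is needed to go from almost all pairs to almost all metrics. As
noted in \cite{BGG}, a non-zero singular matrix also has uniqueness for almost
all pairs. Generic local uniqueness is not enough either; see \cite{Han} for
networks. We therefore compare the products belonging to two metrics $g,g'$ with
the same data. If many metrics have twins, then the twin $g'$ moves when $g$
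moves, so the linearized data of $g$ are linearized data of $g'$. Connelly
\cite{Co} uses this principle for bar frameworks in finite dimensions.

When $n\geq3$ the linearized problem is overdetermined, and singularities of
linearized data are confined to a thin cone \cite{GS}. We show that this cone
records which geodesics pass through a common point. That produces the isometry.

\section{The boundary distance and marked length spectrum problems}
\label{sec:setup}

\subsection{Preliminaries}
Throughout, $M$ is a compact connected manifold of dimension $n\geq3$, metrics
are $C^\infty$, and tensors are symmetric $2$-tensors. For a metric $g$ we write
$\pi:SM\to M$ for the unit tangent bundle, $\varphi_t$ for the geodesic flow,
$X$ for its generator and $\alpha$ for the contact form. The vertical bundle
$\cV=\ker d\pi$ is Lagrangian in $(\ker\alpha,d\alpha)$. In the absence of
conjugate points,
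\begin{equation}\label{eq:noconj}
T(SM)=\R X\oplus\cV\oplus d\varphi_t\cV\quad\text{for } t\neq0 .
\end{equation}
Objects belonging to a second metric $g'$ carry a prime. Functions $f$ and
tensors $w$ on $M$ define functions on either unit tangent bundle by
\[
\hat f(x,v)=f(x),\qquad \hat w(x,v)=\tfrac12w_x(v,v).
\]

\subsection{The inverse problems}
In the {\em boundary case}, a metric is {\em admissible} if it is simple: the
boundary is strictly convex and every exponential map is a diffeomorphism onto
$M$. Each ordered pair $c$ of distinct boundary points is joined by a unique
geodesic $\gamma_c$. When needed we extend the metric to a slightly larger
simple manifold, in which geodesics that leave $M$ do not return. In the {\em
closed case}, a metric is admissible if its sectional curvature is negative.
Each non-trivial free homotopy class $c$ contains a unique closed geodesic
$\gamma_c$. Admissibility is an open condition in both cases.

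The data are the lengths $\Lambda_g(c)$ of the geodesics $\gamma_c$. The metrics
$g,g'$ are {\em equivalent} if $g=F^*g'$ for a diffeomorphism $F$ that fixes the
boundary pointwise (boundary case) or is homotopic to the identity (closed
case). A {\em twin} of $g$ is an admissible metric that has the same data and is
not equivalent to $g$. A metric without twins is {\em rigid}.

A distance preserving homeomorphism is smooth in the interior by the
Myers--Steenrod theorem. If it fixes the boundary, it is the identity in
boundary normal coordinates. By the Arzel\`a--Ascoli theorem, equivalence is
therefore a closed relation, and the pairs of twins form a Borel set.

For a function $G$ on $SM$ we put $IG(c)=\int G(\gamma_c,\dot\gamma_c)\,dt$,
with $t$ the arc length. By the first variation formula, the derivative of
$g\mapsto\Lambda_g(c)$ in the direction $w$ is $I\hat w(c)$.

\subsection{Negligible sets}\label{sec:negl}
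Fix linearly independent real functions $f_1,f_2,\ldots$ whose span is dense in
$C^\infty(M)$. A subspace is {\em rational} if it is spanned by finitely many
rational combinations of them. Fix also independent real random variables
$\xi_j$ with densities, such that $\sum\xi_jf_j$ converges almost surely in
$C^\infty(M)$. Centered Gaussians with sufficiently small variances are an
example. A subset of $C^\infty(M)$ is {\em negligible} if it is meagre and has
measure zero for the law of $\sum\xi_jf_j$. Our results hold for all such
choices.

A Souslin set is a projection of a Borel set in a product of Polish spaces. Let
$\mathcal A$ be the $\sigma$-algebra these sets generate. Its members have the
Baire property and are universally measurable. All the descriptive set theory we
use is in \cite{Ke}.

\begin{lemma}\label{lem:fubini}
Let $E\in\mathcal A$ and let $V$ be a rational subspace. If each $E\cap(f+V)$ is
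covered by countably many compact sets of Lebesgue measure zero in $f+V$, then
$E$ is negligible.
\end{lemma}
\begin{proof}
The space $V$ has a closed complement, so $E$ is meagre by the Kuratowski--Ulam
theorem. Choose $J$ with $V\subset W=\operatorname{span}(f_1,\ldots,f_J)$. By
Fubini's theorem, $E$ meets every translate of $W$ in a Lebesgue null set.
Conditioning on $\sum_{j>J}\xi_jf_j$ shows that $E$ has measure zero.
\end{proof}

\subsection{Fixing the gauge}\label{sec:gauge}
Put $r=1$ in the boundary case and $r=2$ in the closed case. We write
$\|w\|_{-j}$ for the norm dual to $H^j(M)$. When there is a boundary, this is
equivalent to the $H^{-j}$ norm of the extension of $w$ by zero. Fix a dense
sequence of smooth tensors, and let $\ell_k(w)\in\R^k$ list the $L^2$ pairings
of $w$ with the first $k$ of them.

Let $g_0$ be admissible. Let $\cD_0$ and $\cD'$ be the symmetrized covariant
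derivatives of $1$-forms for $g_0$ and $g'$, with formal adjoints taken in the
$L^2$ product of $g_0$. The operator $\cD_0^*\cD_0:H^{r+1}\to H^{r-1}$, with
zero boundary values if there is a boundary, is invertible \cite{Sh}. In the
closed case this uses the absence of Killing fields. Hence $\cD'^*\cD_0$ is
invertible whenever $\|g'-g_0\|_{C^2}<\epsilon(g_0)$. We call
\[
\cS=\{g'\text{ admissible}~|~\cD_0^*g'=0,~\|g'-g_0\|_{C^2}<\epsilon(g_0)\}
\]
the {\em slice} centered at $g_0$.

For every $g'$ close enough to $g_0$ there is a diffeomorphism $\psi$, as close
to the identity in $C^4$ as we wish and fixing the boundary, with
$\cD_0^*\psi^*g'=0$ \cite{CDS,GL}. This is an elliptic system for $\psi$ with
Dirichlet conditions, so $\psi$ is smooth. Since the space of metrics is second
countable, there are {\em countably many slices} such that every admissible
metric is equivalent to a member of one of them.

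\section{Solvability for the boundary distance problem}\label{sec:bd}
We give the interior identity in \S\ref{sec:bdint} and the uniqueness result in
\S\ref{sec:bdae}. The proof is in \S\ref{sec:bdproof}.

\subsection{An interior identity}\label{sec:bdint}
Let $g,g'$ be simple with $\Lambda_g=\Lambda_{g'}$. Over the interior of $M$,
the map $(x,y,t)\mapsto\dot\gamma_{(x,y)}(t)$ gives coordinates on $SM$. By the
first variation formula, $\alpha=dt-d_x\Lambda_g(x,y)$ in these coordinates.
Identifying points with equal coordinates gives a diffeomorphism $\Phi$ between
the interiors of the two unit tangent bundles, with
\begin{equation}\label{eq:conj}
\Phi\circ\varphi_t=\varphi'_t\circ\Phi,\qquad\Phi^*\alpha'=\alpha .
\end{equation}
We measure data in the norm $\|b\|_Y=\sup_c|b(c)|$, and let $\Pi G(z)$ be the
integral of $G$ over the orbit of $z$. Thus $|\Pi G|\leq\|IG\|_Y$.

\begin{lemma}[Interior identity for distances]\label{lem:int}
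There are $K$ and $C$ with the following property. If the function $v$ and the
tensor $w$ are small in $C^K$ and $\Lambda_{e^{2v}g}=\Lambda_{g'+w}$, then
\begin{equation}\label{eq:int}
\|I\hat v-I'\hat w\|_Y\leq C\big(\|v\|_{C^K}^2+\|w\|_{C^K}^2\big).
\end{equation}
\end{lemma}
\begin{proof}
It is enough to prove, for $g$ and likewise for $g'$, that
\begin{equation}\label{eq:taylor}
\|\Lambda_{g+w}-\Lambda_g-I\hat w\|_Y\leq C\|w\|_{C^K}^2 .
\end{equation}
For large $K$, the implicit function theorem shows that $\exp_x^{-1}(y)$ is a
$C^3$ function of $x$, $y$ and the $C^K$ metric. It vanishes for $x=y$. If
$\eta(t)$ is its value for the metric $g+tw$, then
$|\eta^{(j)}(t)|\leq C\dist(x,y)\|w\|_{C^K}^j$ for $j\leq2$. Moreover
$|\eta(t)|$ is comparable to $\dist(x,y)$. So the second derivative in $t$ of
$\Lambda_{g+tw}(x,y)=|\eta(t)|_{g+tw}$ is $O(\|w\|_{C^K}^2)$.
\end{proof}

\subsection{Uniqueness almost everywhere}\label{sec:bdae}

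\begin{theorem}[Uniqueness almost everywhere for simple metrics]\label{thm:bd}
For any metric $\bar g$ on $M$, the set of $f\in C^\infty(M)$ for which
$e^{2f}\bar g$ is simple and not rigid is negligible.
\end{theorem}

\begin{corollary}\label{cor:bd}
The rigid metrics are residual, and hence dense, in the space of simple metrics
with the $C^\infty$ topology.
\end{corollary}
\begin{proof}
The map $(f,\bar g)\mapsto e^{2f}\bar g$ identifies the space of metrics with
the product of $C^\infty(M)$ and the space of metrics with a fixed volume
density. The non-rigid metrics form a Souslin set, whose sections are meagre by
theorem~\ref{thm:bd}. Apply the Kuratowski--Ulam theorem.
\end{proof}

\subsection{A probabilistic interpretation}
Draw a metric $\bar g$ from any distribution, and multiply it by the independent
random factor $\exp(2\sum\xi_jf_j)$. If the resulting metric is simple with
positive probability, then
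\[
\mathbb P[\text{the metric is rigid}~|~\text{the metric is simple}]=1 .
\]
Thus an arbitrarily small random scalar factor removes all twins, including
those in other conformal classes.

\subsection{Proof of uniqueness a.e. for simple metrics}\label{sec:bdproof}
Let $\cS$ be a slice, and let $g$ and $g'\in\cS$ have the same data. We call the
pair $(g,g')$ {\em movable} if for every $k$ and every rational subspace $V$ of
dimension $k+1$ there are $v_i\in V\setminus\{0\}$ and $g'_i\in\cS$ with
\begin{equation}\label{eq:move}
v_i\to0,\quad g'_i\to g'\text{ in }C^\infty,\quad
\Lambda_{e^{2v_i}g}=\Lambda_{g'_i},\quad|\ell_k(g'_i-g')|\leq\|v_i\|_{C^1}.
\end{equation}
The last condition is there because the linearized problem at $g'$ may have a
kernel.

\begin{lemma}\label{lem:select}
Let $B$ be the set of $f$ for which $e^{2f}\bar g$ is admissible and has a twin
in $\cS$. For all $f\in B$ outside a negligible set, some twin $g'\in\cS$ makes
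the pair $(e^{2f}\bar g,g')$ movable.
\end{lemma}
\begin{proof}
The set $B$ is the projection of a Borel set of pairs. By the Jankov--von
Neumann theorem there is an $\mathcal A$-measurable map $\sigma:B\to\cS$ such
that $\sigma(f)$ is a twin of $e^{2f}\bar g$. Up to a meagre set, $B$ is a Borel
set on which $\sigma$ is continuous. By Lusin's theorem, up to a null set, $B$
is a countable union of such sets. It therefore suffices to treat one Borel set
$B_0\subset B$ on which $\sigma$ is continuous.

For a rational $V$ of dimension $k+1$ and an integer $N$, let $E_{V,N}$ be the
set of $f\in B_0$ such that
\[
|\ell_k(\sigma(f+v)-\sigma(f))|\geq\|v\|_{C^1}
\quad\text{whenever } v\in V,~\|v\|_{C^1}<1/N,~f+v\in B_0 .
\]
Its complement in $B_0$ is a Souslin set. Consider the part of $E_{V,N}$ in a
ball of diameter less than $1/N$ in a translate of $V$. There the map
$\ell_k\circ\sigma$ has a Lipschitz inverse. This part is thus a Lipschitz image
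of a subset of $\R^k$, and is covered by countably many compact sets of
dimension at most $k$. By lemma~\ref{lem:fubini}, $E_{V,N}$ is negligible. If
$f\in B_0$ lies in none of these countably many sets, then \eqref{eq:move} holds
with $g'=\sigma(f)$ and $g'_i=\sigma(f+v_i)$.
\end{proof}

Next we need that the linearized problem is solvable up to finitely many
dimensions. This is a variant of the estimates in \cite{SU04}.

\begin{lemma}\label{lem:est}
Let $g'$ lie in the slice centered at $g_0$. There are $k$ and $C$ such that
every smooth tensor $w$ with $\cD_0^*w=0$ satisfies
\[
\|w\|_{-r}\leq C\big(\|I'\hat w\|_Y+|\ell_k(w)|\big).
\]
\end{lemma}
\begin{proof}
Extend $g'$ to simple manifolds $M\Subset M_1\Subset M_2$, extend $g_0$
smoothly, and extend $w$ by zero. The normal operator
\[
Nw(x)=\int_{S'_xM_2}(\Pi'\hat w)(x,v)\,v\otimes v\,dv
\]
is pseudodifferential of order $-1$ and elliptic on solenoidal tensors
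\cite{SU04,SSU}. That is, there are properly supported pseudodifferential
operators $A,B,R$ of orders $1,-1,-1$ such that near $M_1$,
\begin{equation}\label{eq:param}
w=u+\cD'p,\qquad u=ANw+Rw,\qquad p=Bw .
\end{equation}
Put $e=\|I'\hat w\|_Y+\|w\|_{-r-1}$. Since $|Nw|\leq C\|I'\hat w\|_Y$, both $u$
and $p$ are $O(e)$ in $H^{-1}(M_1)$.

On the collar $U=M_1^\circ\setminus M$ we have $\cD'p=-u$. The second
derivatives of $p$ are linear combinations of $p$ and of first derivatives of
$\cD'p$, so they are $O(e)$ in $H^{-2}(U)$. Ne\v cas's inequality \cite{Ne}
states that $\|a\|_{H^j(U)}\leq C(\|\nabla a\|_{H^{j-1}(U)}+\|a\|_{H^{j-1}(U)})$
for integers $j$. Using it with $j=-1$ and then $j=0$ gives
$\|p\|_{L^2(U)}\leq Ce$.

Let $\theta$ be a tensor of norm one in $H^r(M)$. Solve
$\cD'^*\cD_0q=\cD'^*\theta$ with zero boundary values, and put
$\theta_1=\theta-\cD_0q$. Then $\|\theta_1\|_{H^r}\leq C$, $\cD'^*\theta_1=0$ on
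$M$, and $\langle w,\theta\rangle=\langle w,\theta_1\rangle$. Extend $\theta_1$
boundedly to $H^r_0(M_1)$. By \eqref{eq:param},
\[
\langle w,\theta\rangle=\langle u,\theta_1\rangle
+\langle p,\cD'^*\theta_1\rangle_{L^2(U)}=O(e).
\]
Hence $\|w\|_{-r}\leq Ce$. The embedding $H^{-r}\subset H^{-r-1}$ is compact and
the $\ell_k$ together separate points. So for each $\epsilon>0$ there are $k$
and $C_\epsilon$ with $\|w\|_{-r-1}\leq\epsilon\|w\|_{-r}+C_\epsilon|\ell_k(w)|$.
Taking $\epsilon$ small finishes the proof.
\end{proof}

Near an interior point, $\Pi'\hat h=\int\chi(t)\,\varphi_t'^*\hat h\,dt$ for a
cutoff function $\chi$, with the flow taken in the extended manifold. Hence
$\Pi'\hat h$ is defined for every distributional tensor $h$ supported in $M$,
and it depends continuously on $h$. Since $\WF(\hat h)$ annihilates $\cV'$,
\begin{equation}\label{eq:wf}
\text{each covector in }\WF(\Pi'\hat h)\text{ annihilates }
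d\varphi'_{-t}\cV'\text{ for some }t .
\end{equation}
Here $t$ is a time at which the geodesic is in $M$.

\begin{lemma}[Comparison of the linearized problems]\label{lem:range}
If $(g,g')$ is movable, there is $k$ such that every subspace of $C^1(M)$ of
dimension $k+1$ contains a function $f\neq0$ with
\begin{equation}\label{eq:range}
\Pi\hat f=\Phi^*\Pi'\hat h\quad\text{for some tensor $h$ with }\|h\|_{-r}<\infty .
\end{equation}
\end{lemma}
\begin{proof}
Take $k$ from lemma~\ref{lem:est}. First let the subspace $V$ be rational, and
take $v_i,g'_i$ as in \eqref{eq:move}. Put $t_i=\|v_i\|_{C^1}$ and
$w_i=g'_i-g'$. All norms on $V$ are equivalent, so $\|v_i\|_{C^K}^2=o(t_i)$. We
absorb the other quadratic term by interpolation, as in \cite{SU05,GL}. For a
large $K'$,
\[
\|w_i\|_{C^K}^2\leq C\|w_i\|_{-r}\|w_i\|_{C^{K'}}=o(\|w_i\|_{-r}).
\]
Since $\|I\hat v_i\|_Y\leq Ct_i$, lemmas~\ref{lem:int} and \ref{lem:est} give
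\[
\|w_i\|_{-r}\leq C_0t_i+o(t_i)+o(\|w_i\|_{-r}),
\]
where $C_0$ does not depend on $V$. Along a subsequence, $v_i/t_i$ tends to some
$f\in V$ with $\|f\|_{C^1}=1$, and $w_i/t_i$ tends weakly to some $h$ with
$\|h\|_{-r}\leq C_0$. The right side of \eqref{eq:int} is $o(t_i)$. Thus
$t_i^{-1}(\Pi\hat v_i-\Phi^*\Pi'\hat w_i)\to0$, which gives \eqref{eq:range}.

Any subspace of $C^1(M)$ of dimension $k+1$ is a limit of rational ones. The
bounds $\|f\|_{C^1}=1$ and $\|h\|_{-r}\leq C_0$ let us pass to the limit in
\eqref{eq:range} along a subsequence.
\end{proof}

The subspace in lemma~\ref{lem:range} may consist of singular functions. We use
these to locate the vertical bundle of $g'$.

\begin{lemma}\label{lem:vert}
If the conclusion of lemma~\ref{lem:range} holds, there is a smooth function
$\tau$ on the domain of $\Phi$ such that $d\varphi'_{\tau(z)}\,d\Phi\,\cV_z$ is
vertical for every $z$. The point $\varphi'_{\tau(z)}\Phi(z)$ lies over $M$.
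\end{lemma}
\begin{proof}
{\bf Step 1. A singular test function.} Let $z_0=(x_0,v_0)$, and let
$\zeta\neq0$ be a covector at $z_0$ that annihilates $X$ and $\cV$. Then
$\zeta=\pi^*\xi$ with $\xi(v_0)=0$. Take a geodesic ball of small radius
$\epsilon$ and center $y$, whose boundary passes through $x_0$ with conormal
$\xi$. Put $\rho=\epsilon^2-\dist(\cdot,y)^2$. By lemma~\ref{lem:range}, some
non-zero combination $f$ of $\rho_+^2,\ldots,\rho_+^{k+2}$ satisfies
\eqref{eq:range}.

Fix a small $\delta>2\epsilon$. For $z$ near $z_0$, the function
$t\mapsto\rho(\pi\varphi_tz)$ has negative second derivative on
$[-\delta,\delta]$. Its maximum $m(z)$ is smooth, $m(z_0)=0$, and $dm(z_0)$ is a
non-zero multiple of $\zeta$. By the Morse lemma with parameters,
\[
\int_{-\delta}^{\delta}\rho_+^a(\pi\varphi_tz)\,dt=c_a(z)\,m(z)_+^{a+1/2},
\]
with $c_a$ smooth and positive. Therefore near $z_0$ the function
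\begin{equation}\label{eq:local}
\int_{-\delta}^{\delta}\varphi_t^*\hat f\,dt
\end{equation}
is $m_+^{a+1/2}$ times a non-vanishing smooth function, where $a$ is the lowest
exponent occurring in $f$. Its wave front set contains $\zeta$. Geodesics of a
simple metric minimize length, so \eqref{eq:local} equals $\Pi\hat f$ near
$z_0$. Hence $\zeta\in\WF(\Pi\hat f)$.

{\bf Step 2. Existence of $\tau$.} Let $0\neq\eta\in\cV_z$ and take
$\zeta=d\alpha(\eta,\cdot)$. By Step 1, \eqref{eq:wf} and \eqref{eq:range},
$\zeta$ annihilates $d\Phi^{-1}d\varphi'_{-t}\cV'$ for some $t$. This space is
Lagrangian by \eqref{eq:conj}, so it contains $\eta$. In other words, every
$\eta$ lies in the kernel of one of the maps
\[
\cJ_z(t)=d\pi'\,d\varphi'_t\,d\Phi|_{\cV_z}.
\]
These maps describe a Lagrangian family of normal Jacobi fields. The times at
which $\cJ_z(t)$ has a kernel are its focal times, and these are isolated. A
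real vector space of finite dimension is not a countable union of proper
subspaces. So $\cJ_z(\tau(z))=0$ for some $\tau(z)$. As $g'$ has no conjugate
points, there is no other focal time.

{\bf Step 3. Smoothness of $\tau$.} At $(z_0,\tau(z_0))$ the covariant
derivative $\dot\cJ$ is invertible. Nearby, $Z=\cJ\dot\cJ^{-1}$ is a symmetric
endomorphism of the normal space. At that point $Z=0$ and $\dot Z$ is the
identity. So for small $\epsilon'>0$ and $z$ near $z_0$, $Z$ is negative
definite at time $\tau(z_0)-\epsilon'$ and positive definite at time
$\tau(z_0)+\epsilon'$. The only focal time $\tau(z)$ lies between these. Thus
$\tau$ is continuous, and it is smooth by the implicit function theorem for
$\operatorname{tr}Z=0$.
\end{proof}

\begin{lemma}\label{lem:isom}
The function $\tau$ is constant. The point $\pi'\varphi'_\tau\Phi(x,v)$ depends
only on $x$, and it defines a map $F$ with $F^*g'=g$ and
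$dF=\varphi'_\tau\circ\Phi$ on unit vectors.
\end{lemma}
\begin{proof}
Put $e(z)=\varphi'_{\tau(z)}\Phi(z)$ and $F=\pi'\circ e$. By
lemma~\ref{lem:vert}, $dF(\eta)=d\tau(\eta)\,e(z)$ for $\eta\in\cV_z$.

Suppose that $d\tau|_{\cV_z}\neq0$. Since $n\geq3$, the fiber through $z$ has
local coordinates $(\tau,y_1,\ldots,y_{n-2})$ with at least one $y$. In them
$\partial_{y_1}F=0$, so $e=\partial_\tau F$ does not depend on $y_1$. But
$\partial_{y_1}e=d\varphi'_\tau\,d\Phi\,\partial_{y_1}\neq0$, a contradiction.
Hence $\tau$ and $F$ are functions of $x$ alone.

Differentiating along a geodesic gives $dF(v)=(1+d\tau(v))\,e(x,v)$ for unit
vectors $v$. The vectors $dF(v)$ and $dF(-v)$ have the same length, so
$d\tau(v)=0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:bd}]
By \S\ref{sec:gauge} and lemma~\ref{lem:select}, it is enough to show that the
two metrics of a movable pair are equivalent. Apply
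lemmas~\ref{lem:range}--\ref{lem:isom}. The constant $\tau$ is zero, because
$t+\tau\in[0,\Lambda_g(c)]$ for all $t\in(0,\Lambda_g(c))$. Since $dF=\Phi$ is
bijective, $F$ is an isometry between the interiors. It sends $\gamma_c(t)$ to
$\gamma'_c(t)$, so it extends to a distance preserving homeomorphism that fixes
the boundary. Thus $g$ and $g'$ are equivalent.
\end{proof}

\section{Solvability for the marked length spectrum problem}\label{sec:mls}
The argument of \S\ref{sec:bd} extends to closed manifolds. The main new
difficulty is that the conjugacy is not smooth a priori. Standard facts on
Anosov flows are taken from \cite{FH}.

\subsection{An interior identity}
Let $g,g'$ be negatively curved with $\Lambda_g=\Lambda_{g'}$. There is a
homeomorphism $\Phi:SM\to S'M$ with $\Phi\circ\varphi_t=\varphi'_t\circ\Phi$
that sends $\gamma_c$ to $\gamma'_c$, and such that $\pi'\circ\Phi$ is homotopic
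to $\pi$ \cite{Ha92,GKL}. If $\Phi$ is a diffeomorphism, it preserves $X$ and
the stable and unstable bundles $E^s,E^u$. Since $\ker\alpha=E^s\oplus E^u$, it
then satisfies \eqref{eq:conj}.

For a small H\"older exponent $\nu>0$ we now measure data by
\[
\|b\|_Y=\inf\{\|G\|_{C^\nu(SM)}~|~IG=b\}.
\]
If $\Phi$ is a diffeomorphism, $g'$ defines an equivalent norm.

\begin{lemma}[Interior identity for periods]\label{lem:intc}
If $\Phi$ is a diffeomorphism and $\nu$ is small, lemma~\ref{lem:int} holds in
the closed case.
\end{lemma}
\begin{proof}
We use structural stability with parameters \cite{KKPW,GKL}. For small $\nu$ and
large $K$, it gives a $C^2$ map $w\mapsto a_w\in C^\nu(SM)$, defined near $0$ in
$C^K$, with $\Lambda_{g+w}=Ia_w$. Taylor's formula for this map gives
\eqref{eq:taylor}, for $g$ and likewise for $g'$.
\end{proof}

\subsection{Uniqueness almost everywhere}

\begin{theorem}[Uniqueness almost everywhere in negative curvature]
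\label{thm:mls}
For any metric $\bar g$ on the closed manifold $M$, the set of $f\in
C^\infty(M)$ for which $e^{2f}\bar g$ is negatively curved and not rigid is
negligible.
\end{theorem}

The proof of corollary~\ref{cor:bd} then gives the following.

\begin{corollary}
The metrics determined up to equivalence by their marked length spectrum are
residual, and hence dense, in the space of negatively curved metrics with the
$C^\infty$ topology.
\end{corollary}

Let $\mu_1,\ldots,\mu_{n-1}$ be the eigenvalues of modulus less than one of the
linearized return map of a primitive closed geodesic, listed with multiplicity.
The geodesic is {\em non-resonant} if $\mu^\beta=\prod\mu_i^{\beta_i}\neq1$ for
all $\beta\in\mathbb Z^{n-1}\setminus\{0\}$. The next theorem is proved in
Appendix~\ref{sec:smooth}.

\begin{theorem}[Smoothness of the conjugacy]\label{thm:smooth}
If $g$ has one non-resonant closed geodesic, then $\Phi$ is a $C^\infty$
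diffeomorphism.
\end{theorem}

\subsection{Proof of uniqueness a.e. in negative curvature}
Generic properties of return maps go back to \cite{KT}. We obtain the version we
need from one example and analyticity, in the manner of \cite{BGG}.

\begin{lemma}\label{lem:nonres}
Fix a primitive class $c$. The set of $f$ for which $e^{2f}\bar g$ is admissible
and $\gamma_c$ is resonant is negligible.
\end{lemma}
\begin{proof}
Fix $\beta\neq0$. For a symplectic matrix $P$ with eigenvalues $\mu_i^{\pm1}$,
let $Q(P)$ be the product of the numbers $\mu^{\beta'}-1$ over all signed
permutations $\beta'$ of $\beta$. By symmetry, $Q$ is a polynomial in the
entries of $P$. It is non-zero at a generic diagonal symplectic matrix. Let
$q(f)$ be its value at the linearized return map of $\gamma_c$ for
$e^{2f}\bar g$. By the implicit function theorem, $q$ is $C^j$ with respect to a
$C^K$ norm when $K$ is large in terms of $j$. We must show that its zero set is
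negligible.

Fix $f$, and choose an arc of $\gamma_c$, of length $L$, that does not meet the
rest of $\gamma_c$. Let $H(t)$ be a smooth symmetric matrix supported in this
arc. There is a function $v$ with $v=0$ and $dv=0$ along $\gamma_c$, whose
normal Hessian in a parallel frame is $H$. Replacing $f$ by $f+\lambda v$ keeps
$\gamma_c$ a unit speed geodesic. It changes the Jacobi equation from
$\ddot J=-RJ$ to $\ddot J=(\lambda H-R)J$. The return matrix $P(\lambda H)$ of
this equation is entire in $\lambda$.

We claim that $Q(P(H))\neq0$ for some $H$. It suffices to show that the transfer
matrices across the arc are dense in the symplectic group. Their closure
contains the transfer matrices of all equations
\[
\ddot J=-\omega^2J+\textstyle\sum_iS_i\,\delta(t-t_i)J,\qquad S_i=S_i^T .
\]
Take $\omega=2\pi N/L$, so that the arc consists of $N$ full periods. An impulse
at a quarter period contributes an arbitrary upper triangular symplectic shear.
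An impulse at a half period contributes an arbitrary lower triangular one. These
shears generate the symplectic group and $N$ is arbitrary, which proves the
claim.

For this $H$, the entire function $Q(P(\lambda H))$ has a non-zero derivative of
some order $j$ at $\lambda=0$. By continuity, $\partial_v^jq(f)\neq0$ for some
rational combination $v$ of the $f_i$. The zero set of $q$ is therefore covered
by the countably many Borel sets $\{q=0,~\partial_v^jq\neq0\}$. Each of them
meets every line parallel to $v$ in a discrete set, so lemma~\ref{lem:fubini}
applies.
\end{proof}

We next recall the operator that replaces integration over a whole orbit. Let
$E^*$ be the set of covectors that annihilate $\R X\oplus E^s$ or
$\R X\oplus E^u$. No non-zero element of $E^*$ annihilates $\cV$. The resolvents
$\int_0^\infty e^{-\lambda t}\varphi_{\pm t}^*\,dt$ continue meromorphically,
with a simple pole at $\lambda=0$ whose residue is the mean. Let $R_\pm$ be
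their holomorphic parts at $0$, and put $\Pi=R_++R_-$. We use the following
results of Dyatlov and Zworski \cite{DZ} and Guillarmou \cite{Gu}.
\begin{itemize}
\item[i.] For $s>0$ the operator $\Pi:H^s\to H^{-s}$ is bounded, and $\Pi Xu=0$
if $u,Xu\in H^s$.
\item[ii.] The normal operator $N$ built from $\Pi$ is pseudodifferential of
order $-1$ and has a parametrix as in \eqref{eq:param}.
\item[iii.] The operators $R_\pm$ extend continuously to distributions $G$ with
wave front set in a given closed cone disjoint from $E^*$, and
$\WF(R_\pm G)\subset E^*\cup\bigcup_{t\geq0}\varphi_{\pm t}^*\WF(G)$.
\end{itemize}
By the Liv\v sic theorem, a H\"older function $G$ with $IG=0$ equals $Xu$ for a
H\"older function $u$. So (i) gives, for H\"older $G$,
\begin{equation}\label{eq:pi}
\|\Pi G\|_{H^{-1}}\leq C\|IG\|_Y .
\end{equation}

\begin{proof}[Proof of theorem~\ref{thm:mls}]
Lemma~\ref{lem:select} and its proof apply unchanged. By
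lemma~\ref{lem:nonres} and theorem~\ref{thm:smooth}, it remains to show that the
metrics of a movable pair are equivalent when $\Phi$ is a diffeomorphism. In
that case $\Phi^*\Pi'=\Pi\Phi^*$. We go through the other lemmas of
\S\ref{sec:bdproof}.

Lemma~\ref{lem:est} holds with $r=2$. Indeed \eqref{eq:pi} gives
$\|Nw\|_{-1}\leq C\|I'\hat w\|_Y$, so $\|u\|_{-2}\leq Ce$ by (ii). There is no collar, and the rest of the proof is the same.

Lemma~\ref{lem:range} then follows as before, using lemma~\ref{lem:intc},
estimate \eqref{eq:pi}, and the continuity of $h\mapsto\Pi'\hat h$ given by
(iii).

In lemma~\ref{lem:vert}, orbits may return to the support of $f$. Now
$\Pi\hat f$ differs from \eqref{eq:local} by a constant plus
\[
\varphi_\delta^*R_+\hat f+\varphi_{-\delta}^*R_-\h
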